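\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\AZ}{\mathcal A}
\newcommand{\BZ}{\mathcal B}
\newcommand{\CZ}{\mathcal C}
\newcommand{\DZ}{\mathcal D}
\newcommand{\EZ}{\mathcal E}
\newcommand{\FZ}{\mathcal F}
\newcommand{\NZ}{\mathcal N}
\newcommand{\QZ}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Mass transport and a traveling salesman theorem for measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
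We prove a traveling salesman theorem for arbitrary measures, in every dimension and codimension. Let $\mu$ be a probability measure on $\R^d$ whose support has diameter at most one. We show that the square function of its Wasserstein flatness coefficients, computed with Gaussian windows over the scales larger than $\delta$, is comparable to the least entropy of an $n$-dimensional bilipschitz atlas which describes $\mu$ up to an error $\delta$ in the distance $W_2$. No doubling, growth or density condition is assumed. The constants do not depend on $\delta$, and $\delta=0$ is allowed.
\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the geometric quantity measured by the Wasserstein square function of a general measure. Tolsa \cite{To} proved that an Ahlfors--David regular measure is uniformly rectifiable if and only if its coefficients $\alpha_2$, which compare it with flat measures in the distance $W_2$, satisfy a Carleson condition. We remove the regularity assumption and obtain a two-sided estimate: up to constants, the square function is the amount of information needed to parametrize the measure.

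We begin with the definitions. Fix integers $1\le n\le d$, and let $g_r$ be the centered Gaussian density with covariance $r^2\,\mathrm{Id}$. Given a probability measure $\mu$ on $\R^d$, its localization at the point $y$ and the scale $r$ is
$$d\mu_{y,r}(x)=\frac{g_r(y-x)\,d\mu(x)}{g_r*\mu(y)}.$$
The localizations at scale $r$ of the flat $n$-dimensional measures are the Gaussian measures $\NZ(a,r^2P)$, with $a\in\R^d$ and $P$ an orthogonal projection of rank $n$. We set
\begin{align*}
\alpha(y,r)&=\frac1r\,\min_{a,P}\,W_2\bigl(\mu_{y,r},\,\NZ(a,r^2P)\bigr),\\
\beta(y,r)&=\frac1r\,\min_L\Bigl(\int\dist(x,L)^2\,d\mu_{y,r}(x)\Bigr)^{1/2},
\end{align*}
where $L$ runs over the affine $n$-planes. Thus $\alpha$ is the coefficient $\alpha_2$ of \cite{To} with two changes: the bump function is a Gaussian, and it may be recentered on the plane. Clearly $\beta\le\alpha$. For $0\le\delta\le1$, put
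$$\AZ_\delta(\mu)=\int_\delta^1\!\!\int\alpha(y,r)^2\,g_r*\mu(y)\,dy\,\frac{dr}r,$$
and define $\BZ_\delta(\mu)$ in the same way with $\beta$.

Now fix $\lambda>1$. A \emph{chart} is a $\lambda$-bilipschitz map from a closed subset of $\R^n$ into $\R^d$. An \emph{atlas} of a probability measure $\nu$ is a countable decomposition
$$\nu=\sum_j p_j\;f_j\#(\rho_j\,dx),$$
where $p_j>0$, each $f_j$ is a chart, and $\rho_j$ is a probability density on the domain of $f_j$. The \emph{entropy} of the atlas is
$$\sum_jp_j\log\frac1{p_j}+\sum_jp_j\int\rho_j\log^+\!\rho_j\,dx.$$
The first sum is the cost of choosing a chart, and the second one measures the concentration of the mass inside the charts. Let $\CZ_\delta(\mu)$ be the infimum of the entropies of all atlases of all measures $\nu$ with $W_2(\mu,\nu)\le\delta$. It is finite for $\delta>0$ and compactly supported $\mu$. For $\delta=0$ it may be infinite.

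\begin{theorem}\label{teomain}
Let $\mu$ be any probability measure on $\R^d$ with $\diam(\supp\mu)\le1$. For all $0\le\delta\le1$,
$$1+\AZ_\delta(\mu)\approx1+\CZ_\delta(\mu),$$
with constants depending only on $d$ and $\lambda$.
\end{theorem}

For $\delta>0$ the theorem has content for every such measure, including those carried by finite sets. An ingredient of the proof is a precise relationship between $\alpha$ and $\beta$. Denote
$$\DZ_\delta(\mu)=\sum_Q\mu(Q)\log\frac{\mu(Q)}{\delta^n},$$
where $Q$ runs over the cubes of the standard grid of side length $\delta$.

\begin{theorem}\label{teoab}
For $\mu$ as above and $0<\delta\le1$, with constants depending only on $d$,
$$1+\AZ_\delta(\mu)\approx1+\BZ_\delta(\mu)+\max\bigl(\DZ_\delta(\mu),0\bigr)
\quad\text{and}\quad-\DZ_\delta(\mu)\le2\BZ_\delta(\mu)+C.$$
\end{theorem}

Recall that a measure is $n$-rectifiable if it is absolutely continuous with respect to $\HH^n$ and is carried by countably many Lipschitz images of $\R^n$.

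\begin{coro}\label{coro}
Let $\mu$ be as above.
\begin{itemize}
\item[(a)] $\mu$ is $n$-rectifiable if and only if it is a countable convex combination of probability measures $\mu_j$ with $\AZ_0(\mu_j)<\infty$.
\item[(b)] If $\AZ_0(\mu)\le M$, then the image of some chart has $\mu$-measure at least $e^{-C(1+M)}$. For $n<d$ the exponential dependence is sharp.
\item[(c)] If $\Psi:\supp\mu\to\R^d$ is bilipschitz and its image has diameter at most $1$, then $1+\AZ_0(\Psi\#\mu)\approx1+\AZ_0(\mu)$, with constants depending on $d$ and the bilipschitz constant.
\end{itemize}
\end{coro}

Let us compare with earlier work. The model is the theorem of Jones \cite{J1} and Okikiolu \cite{Ok}, which estimates the length of the shortest curve through a set by a sum of $\beta$ coefficients. For measures and $n=1$, see Lerman \cite{Le} and Badger and Schul \cite{BS}. In higher dimensions, David and Semmes \cite{DS} treated Ahlfors--David regular sets, and Azzam and Schul \cite{AS} and Hyde \cite{Hy} obtained two-sided estimates for sets in terms of Hausdorff measure. David and Toro \cite{DT} and Edelen, Naber and Valtorta \cite{ENV} deduced parametrizations and measure bounds from bounds on square functions.

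For general measures, rectifiability has been characterized by the almost everywhere finiteness of a square function. This was done with $\beta_2$, under a density hypothesis, in \cite{To2,AT}; with $W_1$, under a doubling hypothesis, in \cite{ATT}; and with $W_2$, under no hypothesis, by D\k{a}browski \cite{Da1,Da2}. The last result is the closest to ours, and part (a) of the corollary is a variant of it. It is qualitative, however. To our knowledge, no two-sided estimate in terms of parametrizations was known for arbitrary measures when $n\ge2$.

We point out two limitations. Our estimates concern Gaussian windows, whose tails are used in Lemma \ref{lemballs}, and we do not claim them for compactly supported ones. Also, we do not characterize the singular measures carried by Lipschitz images of $\R^n$.

The proof views $\mu_{y,r}$ as the law of a random point of $\mu$ conditioned on a noisy observation. This is Eldan's stochastic localization \cite{El}. We borrow the coupling in Lemma \ref{lemcoupling} from Eldan, Mikulincer and Zhai \cite{EMZ}, and the formula for the mutual information from Guo, Shamai and Verd\'u \cite{GSV}. Its connection with dimension was studied by Wu and Verd\'u \cite{WV}. To build the atlas we construct one random chart which contains each point with a controlled probability. This plays the role of Jones' coding argument \cite{J2}.

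Section \ref{secprel} contains notation and the facts we use on Gaussian localization. Theorem \ref{teoab} is proved in Section \ref{secab}. The two inequalities of Theorem \ref{teomain} are proved in Sections \ref{secupper} and \ref{seclower}, except for a geometric lemma left to Section \ref{secchart}.

\section{Preliminaries}\label{secprel}

Implicit constants depend only on $d$ and $\lambda$, and only on $d$ in this section and the next. Balls are closed. For a matrix, $|M|$ is the Hilbert--Schmidt norm. For a projection, $P^\perp=\mathrm{Id}-P$. If $P,P'$ have the same rank, then $|P-P'|=\sqrt2\,|P^\perp P'|$. Minimizers are always chosen measurably.

We write $H$ for Shannon entropy, $h$ for differential entropy, $I(\cdot\,;\cdot)$ for mutual information and $\KL$ for relative entropy; see \cite{CT}. A random vector in $\mathbb Z^d$ with bounded second moment has bounded entropy. A random positive integer $J$ satisfies $H(J)\le2\,\E\log J+1$. By the joint convexity of $\KL$,
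\begin{equation}\label{eqkl}
\KL(\nu*g_1\,\|\,\nu'*g_1)\le\tfrac12W_2(\nu,\nu')^2.
\end{equation}

From now on $\mu$ is as in Theorem \ref{teomain}. Unless stated otherwise, $\delta>0$ and $S=\delta^{-2}$. Let $X$ have law $\mu$, let $(B_s)$ be an independent Brownian motion in $\R^d$, and put
$$\xi_s=sX+B_s,\qquad Y_s=\xi_s/s,\qquad\FZ_s=\sigma(\xi_u:u\le s).$$
For fixed $s$ we have $Y_s=X+rZ$, where $r=s^{-1/2}$ and $Z$ is a standard Gaussian independent of $X$. By Bayes' rule, the law of $X$ given $\FZ_s$ is $\mu_{Y_s,r}$. Denote its mean by $\bar x_s$ and its covariance by $\Gamma_s/s$. Let $P_s$ be the projection onto the span of $n$ leading eigenvectors of $\Gamma_s$. With $\alpha_s=\alpha(Y_s,r)$ and $\beta_s=\beta(Y_s,r)$,
$$\beta_s^2=\tr(P_s^\perp\Gamma_s),\qquad
\AZ_\delta=\frac12\int_1^S\E\alpha_s^2\,\frac{ds}s,\qquad
\BZ_\delta=\frac12\int_1^S\E\beta_s^2\,\frac{ds}s.$$

We use the standard filtering equations (see \cite{El,EMZ}). The process $V_s=\xi_s-\int_0^s\bar x_u\,du$ is an $(\FZ_s)$-Brownian motion, and
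\begin{equation}\label{eqsde}
d\bar x_s=\frac{\Gamma_s}s\,(d\xi_s-\bar x_s\,ds),\qquad X-\bar x_s=\int_s^\infty\frac{\Gamma_u}u\,dV_u.
\end{equation}
The first equation is It\^o's formula for a smooth function of $(\xi_s,s)$. It therefore also holds conditionally on $X=x$. We write $\E_x$ for the corresponding expectation.

Let $\tau(s)=\E\tr\Gamma_s=s\,\E|X-\bar x_s|^2$. Then $\tau(1)\le1$, and comparing $\bar x_s$ with $Y_s$ gives $\tau\le d$. By \eqref{eqsde},
\begin{equation}\label{eqtau}
s\,\tau'(s)=\tau(s)-\E|\Gamma_s|^2.
\end{equation}
By \cite{GSV}, the function $I(s)=I(X;Y_s)$ satisfies $sI'(s)=\tau(s)/2$. We put
\begin{equation}\label{eqE}
\EZ(s)=\frac n2\log s-I(s),\quad\text{so that}\quad s\,\EZ'(s)=\frac{n-\tau(s)}2,\quad-\frac12\le\EZ(1)\le0.
\end{equation}

Suppose that $T$ is a discrete function of $X$ whose level sets have diameter $\lesssim\delta$. The mutual information $I(S)$ of any measure is at most $S/2$ times its variance. Hence
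\begin{equation}\label{eqT}
I(S)\le H(T)+I(X;Y_S\,|\,T)\le H(T)+C.
\end{equation}
If $T$ is the grid cube of side $\delta$ containing $X$, then also $H(T\,|\,Y_S)\lesssim1$, because $\E|X-Y_S|^2=d\delta^2$. Thus
\begin{equation}\label{eqED}
|\EZ(S)-\DZ_\delta|\lesssim1.
\end{equation}

\section{Relationship between the coefficients $\alpha$, $\beta$ and the entropy}\label{secab}

We compare everything with the auxiliary square function
$$\QZ_\delta=\int_1^S\E\bigl(|\Gamma_s-P_s|^2+\beta_s^2\bigr)\,\frac{ds}s.$$

\begin{lemma}\label{lemid}
We have the identity
$$\int_1^S\E|\Gamma_s-P_s|^2\,\frac{ds}s=4\BZ_\delta+2\EZ(S)-2\EZ(1)+\tau(1)-\tau(S).$$
\end{lemma}

\begin{proof}
Since $\tr(P_s\Gamma_s)=\tr\Gamma_s-\beta_s^2$,
$$|\Gamma_s-P_s|^2=\bigl(|\Gamma_s|^2-\tr\Gamma_s\bigr)+(n-\tr\Gamma_s)+2\beta_s^2.$$
Take expectations and integrate, using \eqref{eqtau} and \eqref{eqE}.
\end{proof}

\begin{lemma}\label{lemcoupling}
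We have $\AZ_\delta\lesssim1+\QZ_\delta$.
\end{lemma}

\begin{proof}
Given $\FZ_s$, the vector $\bar x_s+\int_s^\infty P_s\,dV_u/u$ has law $\NZ(\bar x_s,P_s/s)$. Coupling it with $X$ by means of \eqref{eqsde} gives
$$\E\alpha_s^2\le s\int_s^\infty\E|\Gamma_u-P_s|^2\,\frac{du}{u^2}.$$
Now
$$|\Gamma_u-P_s|\le|\Gamma_u-P_u|+\sqrt2\,|P_s^\perp P_u|\le3|\Gamma_u-P_u|+2|P_s^\perp\Gamma_u|.$$
By \eqref{eqsde} again,
$$s\int_s^\infty\E|P_s^\perp\Gamma_u|^2\,\frac{du}{u^2}=s\,\E|P_s^\perp(X-\bar x_s)|^2=\E\beta_s^2.$$
Integrating in $ds/s$ over $[1,S]$, we obtain
$$\AZ_\delta\lesssim\QZ_\delta+S\int_S^\infty\E|\Gamma_u-P_u|^2\,\frac{du}{u^2}.$$
The last term is at most $2\tau(S)+2n$.
\end{proof}

\begin{lemma}\label{lement}
We have $\EZ(S)\le C(1+\AZ_\delta)$.
\end{lemma}

\begin{proof}
Condition on $\FZ_s$. Let $(a,P)$ realize $\alpha_s$, and let $\nu$ be the conditional law of $\sqrt s\,(X-a)$. The observation made between the times $s$ and $2s$ is equivalent to $\sqrt s\,(X-a)$ plus an independent standard Gaussian. Therefore
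$$I(2s)-I(s)=\E\bigl[h(\nu*g_1)-h(g_1)\bigr].$$

Let $q$ be the density of $\NZ(0,\mathrm{Id}+P)$. By \eqref{eqkl}, $\KL(\nu*g_1\|q)\le\alpha_s^2/2$. The matrix $M$ of second moments of $\nu$ satisfies $M\ge\Gamma_s$. Also, $(\mathrm{Id}+P)^{-1}$ is at least $\frac12\mathrm{Id}$ and has trace $d-n/2$. So
\begin{align*}
h(\nu*g_1)&=\frac d2\log(2\pi)+\frac n2\log2+\frac12\tr\bigl[(\mathrm{Id}+P)^{-1}(\mathrm{Id}+M)\bigr]-\KL(\nu*g_1\|q)\\
&\ge h(g_1)+\frac n2\log2+\frac{\tr\Gamma_s-n}4-\frac{\alpha_s^2}2.
\end{align*}
In view of \eqref{eqE}, this says that
$$\EZ(2s)-\EZ(s)\le\tfrac12\,s\,\EZ'(s)+\tfrac12\,\E\alpha_s^2.$$
Integrate in $ds/s$ over $[1,S]$. Since $|s\EZ'|\le d/2$, the left side gives $\EZ(S)\log2+O(1)$. The right side gives $\frac12\EZ(S)+\AZ_\delta+O(1)$. As $\log2>\frac12$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoab}]
By the three lemmas and the inequality $\beta\le\alpha$,
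\begin{equation}\label{eqchain}
1+\AZ_\delta\lesssim1+\QZ_\delta\lesssim1+\BZ_\delta+\max(\EZ(S),0)\lesssim1+\AZ_\delta.
\end{equation}
The left side in Lemma \ref{lemid} is nonnegative, so $-\EZ(S)\le2\BZ_\delta+1$. It remains to apply \eqref{eqED}.
\end{proof}

\section{The coefficients $\alpha$ on measures with an atlas}\label{secupper}

\subsection{The case of one chart}
The estimate of $\BZ_\delta$ in the next lemma is a form of Dorronsoro's theorem \cite{Do}.

\begin{lemma}\label{lemone}
Let $f$ be a chart and let $U$ be a random point of its domain, with density $\rho$. Suppose that $|X-f(U)|\le\sqrt d\,\delta$. Then
$$\AZ_\delta(\mu)\lesssim1+\int\rho\log^+\!\rho.$$
\end{lemma}

\begin{proof}
Notice that $\rho$ is supported in a ball of radius $\lesssim1$. We take the Brownian motion independent of $(X,U)$. Fix $\delta\le r\le1$ and write $Y=X+rZ$. Let $(X',U')$ be a copy of $(X,U)$ which is conditionally independent of it given $Y$, and put $Z'=(Y-X')/r$. The triples $(X,U,Z)$ and $(X',U',Z')$ are exchangeable, and
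\begin{equation}\label{equu}
|U-U'|\lesssim r\,\bigl(1+\max(|Z|,|Z'|)\bigr).
\end{equation}
For $r=\delta$ this gives $\E|U-\E[U|Y]|^2\lesssim\delta^2$. Gaussians maximize the differential entropy for a given variance, so $h(U|Y)\le n\log\delta+C$. Since $I(S)\ge I(U;Y)=h(U)-h(U|Y)$, we get
$$\EZ(S)\le C+\int\rho\log\rho.$$
By \eqref{eqchain}, it remains to estimate $\BZ_\delta$.

Extend $f$ to a Lipschitz map on $\R^n$. Let $f_r$ be its convolution with the Gaussian of covariance $r^2\,\mathrm{Id}$ in $\R^n$, and let $G_r=r|D^2f_r|$. To bound $\beta(Y,r)$ we use an $n$-plane containing the image of the tangent affine map of $f_r$ at $U'$. We apply Taylor's formula and \eqref{equu}. By exchangeability, we may assume in the remainder term that $|Z|\ge|Z'|$. This yields
\begin{multline*}
\E\,\beta(Y,r)^2\lesssim\frac{\delta^2}{r^2}+\E\,\frac{|f(U)-f_r(U)|^2}{r^2}\\
+\E\Bigl[(1+|Z|)^4\sup_{|v-U|\le Cr(1+|Z|)}G_r(v)^2\Bigr].
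\end{multline*}
Since $\partial_rf_r=r\Delta f_r$, Hardy's inequality gives, at every point,
$$\int_0^1\frac{|f-f_r|^2}{r^2}\,\frac{dr}r\lesssim\int_0^1G_r^2\,\frac{dr}r.$$

Let $K_r(u)=r^{-n}(1+|u|/r)^{-n-1}$. By the semigroup property and Jensen's inequality, $G_r^2$ is at most twice a Gaussian average, at scale $r/\sqrt2$, of $G_{r/\sqrt2}^2$. As $Z$ is independent of $U$ and has Gaussian tails, we conclude that
$$\BZ_\delta\lesssim1+\int_0^1\!\!\int_{\R^n}K_r*\rho(v)\;G_r(v)^2\,dv\,\frac{dr}r.$$
The measure $G_r(v)^2\,dv\,dr/r$ is a Carleson measure, because $Df$ is bounded \cite[Chapter IV]{St}. By Carleson's inequality \cite[Chapter II]{St}, the double integral is controlled by the $L^1$ norm of the nontangential maximal function of $K_r*\rho$ over $r\le1$. Near the support of $\rho$, this function is controlled by the Hardy--Littlewood maximal function of $\rho$. Far from the support it decays like $|v|^{-n-1}$. The $L\log L$ maximal inequality completes the proof.
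\end{proof}

\subsection{Mixtures}

\begin{lemma}\label{lemmix}
If $\mu=\sum_jp_j\mu_j$ is a convex combination of probability measures, then
$$\AZ_\delta(\mu)\lesssim\sum_jp_j\,\AZ_\delta(\mu_j)+\sum_jp_j\log\frac1{p_j}.$$
\end{lemma}

\begin{proof}
Let $J$ be a random index with law $(p_j)$ such that $X$ has law $\mu_j$ given $J=j$. We may assume $H(J)<\infty$. The function $\iota(s)=I(J;Y_s)$ is nondecreasing and at most $H(J)$.

Condition on $\FZ_s$, and let $q_j$ be the conditional law of $J$. The conditional law of $\sqrt s\,X$ is $\nu=\sum_jq_j\nu_j$, where $\nu_j$ is the rescaled localization of $\mu_j$. Denote the mean of $\nu_j$ by $b_j$. Let $\gamma_j=\NZ(a_j,P^j)$ minimize $W_2(\nu_j,\gamma_j)=:\eta_j$. Then $|a_j-b_j|\le\eta_j$, and the convexity of $W_2^2$ gives
$$\alpha_s^2\le\sum_{i,j}q_iq_jW_2(\nu_j,\gamma_i)^2\lesssim\sum_jq_j\eta_j^2+\sum_{i,j}q_iq_j\bigl(|b_i-b_j|^2+|P^i-P^j|^2\bigr).$$
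We take expectations and integrate in $ds/s$ over $[1,S]$. The first sum gives $2\sum_jp_j\AZ_\delta(\mu_j)$.

For the means, we have $\iota(s)=I(X;Y_s)-I(X;Y_s|J)$. The formula for $I'$ and the decomposition of the variance show that
$$\E\sum_{i,j}q_iq_j|b_i-b_j|^2=4s\,\iota'(s).$$
So these terms contribute at most $4H(J)$.

For the projections, recall that the Hellinger affinity of two Gaussians with covariances $M,M'$ is at most
$$(\det M\det M')^{1/4}\det\bigl((M+M')/2\bigr)^{-1/2},$$
whatever their means. By the strict concavity of $\log\det$, the Hellinger distance between $\gamma_i*g_1$ and $\gamma_j*g_1$ is thus $\gtrsim|P^i-P^j|$. The squared Hellinger distance is bounded by $\KL$. So the triangle inequality and \eqref{eqkl} give
$$\sum_{i,j}q_iq_j|P^i-P^j|^2\lesssim\sum_jq_j\eta_j^2+\sum_jq_j\KL(\nu_j*g_1\,\|\,\nu*g_1).$$
The expectation of the last sum is $\iota(2s)-\iota(s)$, whose integral is at most $H(J)\log2$.
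\end{proof}

\subsection{Proof of the estimate $\AZ_\delta\lesssim1+\CZ_\delta$}
Take an atlas $(p_j,f_j,\rho_j)$ of a measure within distance $\delta$ of $\mu$. We can realize $X$ together with a pair $(J,U)$ so that $J$ has law $(p_j)$, $U$ has density $\rho_j$ given $J=j$, and
$$\E|X-f_J(U)|^2\le\delta^2.$$
Let $J'\in\mathbb Z^d$ be the coordinatewise integer part of $(X-f_J(U))/\delta$. Then $H(J')\lesssim1$.

Given $(J,J')=(j,j')$, Lemma \ref{lemone} applies with the chart $f_j+\delta j'$. The conditional density of $U$ is at most $\rho_j/\PP(J'=j'\,|\,J=j)$. Lemma \ref{lemmix}, with the index $(J,J')$, now gives
$$\AZ_\delta(\mu)\lesssim1+H(J)+H(J')+\E\log^+\!\rho_J(U).$$
This proves the estimate for $\delta>0$. The case $\delta=0$ follows by monotone convergence, since $\CZ_\delta\le\CZ_0$.

\section{The construction of an atlas}\label{seclower}

\subsection{From Gaussian windows to balls}
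For $x\in\supp\mu$ and $r=s^{-1/2}$, define
$$w(x,s)=s\,\E_x\int|x-x'|^2\,d\mu_{Y_s,r}(x').$$

\begin{lemma}\label{lemw}
We have
$$\int\!\!\int_1^S\bigl(w(x,s)-6d\bigr)_+\,\frac{ds}s\,d\mu(x)\lesssim1+\AZ_\delta.$$
\end{lemma}

\begin{proof}
Let $\zeta_s=\sqrt s\,(X-\bar x_s)$ and $v(s)=\E_x|\zeta_s|^2$. Given $X=x$ we have $d\xi_s=x\,ds+dB_s$. By \eqref{eqsde} and It\^o's formula,
$$s\,v'(s)=\E_x\bigl[|\zeta_s|^2-2\langle\Gamma_s\zeta_s,\zeta_s\rangle+|\Gamma_s|^2\bigr].$$
If $|\Gamma_s-P_s|\le\frac14$, then $\Gamma_s\ge\frac34P_s$. It follows that $sv'\le-\frac12v+2n+R$, where
$$R(x,s)=\E_x\Bigl[\tfrac32|P_s^\perp\zeta_s|^2+\tfrac32|\zeta_s|^2\,\chi_{\{|\Gamma_s-P_s|>1/4\}}+2|\Gamma_s-P_s|^2\Bigr].$$
As $v(1)\le1$, we deduce
$$\int_1^S(v-4n)_+\,\frac{ds}s\le2\int_1^SR\,\frac{ds}s.$$
The covariance of $\zeta_s$ given $\FZ_s$ is $\Gamma_s$, and $\tr\Gamma_s\le2d+|\Gamma_s-P_s|^2$. Therefore
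$$\int R(x,s)\,d\mu(x)\lesssim\E\bigl(\beta_s^2+|\Gamma_s-P_s|^2\bigr).$$
Finally,
$$w=v+\E_x\tr\Gamma_s\le6d+(v-4n)_++\E_x|\Gamma_s-P_s|^2,$$
and we conclude by \eqref{eqchain}.
\end{proof}

We will use four constants, chosen in this order:
\begin{itemize}
\item $c_1=c_1(d)$, from Lemma \ref{lemballs};
\item $\kappa\in(0,\frac1{10})$, from Lemma \ref{lemchart};
\item $\Lambda_*=\Lambda_*(d,\kappa)$, from Lemma \ref{lemballs};
\item $\ve=\frac12\kappa\,e^{-\Lambda_*/2}$.
\end{itemize}
Let $r_k=2^{-k}$, and let $N$ be the least integer with $r_N\le\delta/2$. For $z\in\supp\mu$ and $0\le k<N$, define
\begin{align*}
b_k(z)^2&=\frac1{r_k^2\,\mu(B(z,10r_k))}\min_L\int_{B(z,10r_k)}\dist(x,L)^2\,d\mu(x),\\
\Lambda_k(z)&=\log\frac{\mu(B(z,10r_k))}{\mu(B(z,\kappa r_k/2))}.
\end{align*}
We say that $(z,k)$ is \emph{spread} if, for every affine $(n-1)$-plane $\Pi$,
$$\int_{B(z,r_k)}\dist(x,\Pi)^2\,d\mu(x)\ge c_1r_k^2\,\mu(B(z,10r_k)).$$
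Taking $\Pi$ through $z$, we see that in this case
\begin{equation}\label{eqspread}
\mu(B(z,r_k))\ge c_1\,\mu(B(z,10r_k)).
\end{equation}
Set $\phi_k(z)=\min(1,b_k(z)^2)$ if $(z,k)$ is spread and $\Lambda_k(z)\le\Lambda_*$. Otherwise set $\phi_k(z)=1$. We also record that, for $A\ge1$,
\begin{equation}\label{eqcover}
\int_{B(z,At)}\frac{d\mu(x)}{\mu(B(x,t))}\lesssim A^d.
\end{equation}
To see this, cover the ball by sets of diameter at most $t$.

\begin{lemma}\label{lemballs}
If $c_1$ is small and $\Lambda_*$ is large, then
$$\sum_{k<N}\int\bigl(\phi_k+\Lambda_k\,\chi_{\{\Lambda_k>\Lambda_*\}}\bigr)\,d\mu\lesssim1+\AZ_\delta.$$
\end{lemma}

\begin{proof}
Write $r=r_k$ and $M=10\sqrt d$. In each step we use Gaussian windows of some scale $t=s^{-1/2}$. In the first two steps $t\approx r$, and we discard the boundedly many $k$ for which $t$ may be smaller than $\delta$. This is allowed since $\phi_k\le1$.

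\emph{The coefficients $b_k$.} For $r/2\le t\le r$ we have
$$\E\beta_s^2=t^{-2}\int\min_L\int\dist(x,L)^2g_t(y-x)\,d\mu(x)\,dy.$$
The minimum is $\gtrsim r^{2-d}\,b_k(z)^2\mu(B(z,10r))$ for every $z\in B(y,r)\cap\supp\mu$. Hence it is $\gtrsim r^{2-d}\int_{B(y,r)}b_k^2\,d\mu$. Integrating in $y$ gives $\int b_k^2\,d\mu\lesssim\E\beta_s^2$. Now integrate in $dt/t$ and sum in $k$.

\emph{Pairs which are not spread.} Let $r/(20M)\le t\le r/(10M)$, and suppose that $w(z,s)\le12d$ and $\E_z\alpha_s^2\le10^{-5}$. By Markov's inequality, there is $y\in B(z,Mt)$ such that
$$\int|z-x|^2\,d\mu_{y,t}(x)\le M^2t^2\quad\text{and}\quad\alpha(y,t)\le10^{-2}.$$
The first bound gives $\mu_{y,t}(B(z,r))\ge0.99$. Given an $(n-1)$-plane $\Pi$, every measure $\NZ(a,t^2P)$ gives mass at least $0.6$ to $\{\dist(\cdot,\Pi)\ge t/2\}$. So the second bound implies
$$\mu_{y,t}\bigl(\{x\in B(z,r):\dist(x,\Pi)\ge t/4\}\bigr)\ge\tfrac12.$$
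The weight $g_t(y-\cdot)$ is comparable to a constant on $B(z,10r)$, with bounds depending only on $d$. Thus $(z,k)$ is spread if $c_1$ is small.

Consequently, if $(z,k)$ is not spread, then $(w(z,s)-6d)_++\E_z\alpha_s^2\gtrsim1$ for all $t$ in the above range. The contribution of these pairs is controlled by Lemma \ref{lemw}.

\emph{Large values of $\Lambda_k$.} Suppose that $\Lambda=\Lambda_k(z)$ satisfies $\Lambda_*<\Lambda\le r^2/\delta^2$. Consider the scales $t$ with
\begin{equation}\label{eqwindow}
122\,r^2/\Lambda\le t^2\le244\,r^2/\Lambda.
\end{equation}
For $\Lambda_*$ large, they satisfy $\delta\le t\le r/M$. If $|y-z|\le Mt$, then $e^{-|x-y|^2/2t^2}\ge e^{-\Lambda/2}$ on $B(z,10r)$. Therefore
$$\mu_{y,t}(B(z,\kappa r/2))\le e^{-\Lambda/2}\le\tfrac12.$$
It follows that $w(z,s)\ge\kappa^2r^2/(9t^2)$, which exceeds $12d$ if $\Lambda_*$ is large. Thus
$$(w(z,s)-6d)_+\gtrsim r_k^2/t^2\approx\Lambda_k(z).$$
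For fixed $z$ and $t$, the sum of $r_k^2/t^2$ over the indices $k$ for which \eqref{eqwindow} holds is comparable to its largest term. Hence
$$\sum_k\Lambda_k(z)\,\chi_{\{\Lambda_*<\Lambda_k(z)\le r_k^2/\delta^2\}}\lesssim\int_1^S(w(z,s)-6d)_+\,\frac{ds}s,$$
and Lemma \ref{lemw} applies again.

Finally, $\int e^{\Lambda_k}\,d\mu\lesssim1$ by \eqref{eqcover}. So the integral of $\Lambda_k$ over $\{\Lambda_k>r_k^2/\delta^2\}$ is at most $\delta^2r_k^{-2}\int\Lambda_k^2\,d\mu\lesssim\delta^2/r_k^2$. The sum of these bounds over $k<N$ is $\lesssim1$.
\end{proof}

\subsection{Approximating planes and gaps}
For $x\in\supp\mu$ and $k<N$, let $\ve_k(x)^2$ be the mean of $\phi_k$ on $B(x,\kappa r_k/2)$ with respect to $\mu$. By \eqref{eqcover},
\begin{equation}\label{eqeps}
\int\ve_k^2\,d\mu\lesssim\int\phi_k\,d\mu.
\end{equation}
If $\ve_k(x)\le2\ve$, choose $z\in B(x,\kappa r_k/2)\cap\supp\mu$ with $\phi_k(z)\le\ve_k(x)^2$. Then $(z,k)$ is spread, $\Lambda_k(z)\le\Lambda_*$, and $b_k(z)\le\ve_k(x)$. Let $L_k^x$ be a plane realizing $b_k(z)$. We denote by $\pi_k^x$ the orthogonal projection onto it, and by $P_k^x$ the linear part of $\pi_k^x$.

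\begin{lemma}\label{lemplanes}
Whenever the planes involved are defined,
\begin{equation}\label{eqnear}
\dist(x,L_k^x)\le2\kappa r_k.
\end{equation}
Moreover, if $|x-x'|\le2r_k$, $k'\in\{k,k+1\}$ and $u\in B(x,4r_k)$, then
\begin{equation}\label{eqcoh}
|P_k^x-P_{k'}^{x'}|+\frac{|\pi_k^x(u)-\pi_{k'}^{x'}(u)|}{r_k}\le c_2\bigl(\ve_k(x)+\ve_{k'}(x')\bigr),
\end{equation}
where $c_2$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $z,z'$ be the points chosen for $(x,k)$ and $(x',k')$. Some point of $B(z,\kappa r_k/2)$ lies within distance $e^{\Lambda_*/2}b_k(z)r_k\le\kappa r_k$ of $L_k^x$. This gives \eqref{eqnear}.

Let $\sigma$ be the restriction of $\mu$ to $B(z',r_{k'})$, and let $m=\mu(B(z',10r_{k'}))$. Since $|z-z'|\le3r_k$, the measure $\sigma$ is supported in $B(z,10r_k)$. By \eqref{eqspread}, we also have $m\ge\mu(B(z,r_k))\ge c_1\mu(B(z,10r_k))$. So for both $L=L_k^x$ and $L=L_{k'}^{x'}$,
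$$\int\dist(\cdot,L)^2\,d\sigma\lesssim\bigl(\ve_k(x)+\ve_{k'}(x')\bigr)^2r_k^2\,m.$$

Let $\bar z$ be the barycenter of $\sigma$ and let $M$ be its matrix of centered second moments. Let $P_*$ be the projection onto $n$ leading eigenvectors of $M$. As $(z',k')$ is spread, $\|\sigma\|\gtrsim m$ and the $n$-th eigenvalue of $M$ is $\gtrsim r_k^2m$. Hence, for any $n$-plane $L$ with direction $P$,
\begin{align*}
\int\dist(\cdot,L)^2\,d\sigma&=\|\sigma\|\dist(\bar z,L)^2+\tr(P^\perp M)\\
&\gtrsim m\bigl(\dist(\bar z,L)^2+r_k^2\,|P-P_*|^2\bigr).
\end{align*}
These estimates imply \eqref{eqcoh}. Their constants depend only on $d$ and $c_1$.
\end{proof}

Given a set $F$ and $x\in F$, we say that $k\ge0$ is a \emph{gap} of $F$ at $x$ if
$$F\cap B(x,r_k)\subset B(x,\kappa r_k).$$
The next lemma says that flatness only has to be controlled between consecutive gaps. We prove it in Section \ref{secchart}.

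\begin{lemma}\label{lemchart}
Let $\kappa$ be small enough, depending only on $d$, $\lambda$ and $c_2$. Let $F\subset\R^d$ be a finite set with $\diam F\le1$. Suppose that, whenever $k$ is not a gap at $x\in F$, we are given a number $\ve_k(x)\ge0$ and an $n$-plane $L_k^x$, and that \eqref{eqnear} and \eqref{eqcoh} hold. Suppose also that
$$\sum_{k\in\mathcal I}\ve_k(x)^2\le\kappa^2$$
for each $x\in F$ and each interval of integers $\mathcal I$ containing no gap at $x$. Then there is a $\sqrt\lambda$-bilipschitz map from $F$ into $\R^n$.
\end{lemma}

\subsection{A random chart}
We call a set \emph{separated} if its points are at mutual distances larger than $r_N$.

\begin{lemma}\label{lemrandom}
There is a random Borel set $E\subset\supp\mu$ such that every separated subset of $E$ has a $\sqrt\lambda$-bilipschitz embedding into $\R^n$, and
$$\int\log\frac1{\PP(x\in E)}\,d\mu(x)\lesssim1+\AZ_\delta.$$
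\end{lemma}

\begin{proof}
For each $x\in\supp\mu$ we form disjoint sets of indices in $[0,N)$, which we call the \emph{blocks} of $x$. Every $k$ with $\ve_k(x)\ge\ve$ is a block by itself. The other indices are taken in increasing order and grouped into blocks on which $\ve^2\le\sum\ve_k(x)^2<2\ve^2$. A last group with sum smaller than $\ve^2$ may be left over, and it is not a block. The number of blocks is at most $\ve^{-2}\sum_k\ve_k(x)^2$. If an interval $\mathcal I\subset[0,N)$ contains no whole block, then it meets at most two groups, and so
\begin{equation}\label{eqblock}
\sum_{k\in\mathcal I}\ve_k(x)^2\le4\ve^2\le\kappa^2.
\end{equation}

Let $\mathcal P_k$, $0\le k<N$, be independent Poisson point processes with the finite intensities
$$d\omega_k(z)=\frac{\phi_k(z)}{\mu(B(z,2r_k))}\,d\mu(z).$$
We put $x$ in $E$ when both of the following conditions hold:
\begin{itemize}
\item[(i)] for every $k<N$, $\mathcal P_k$ has no point in $B(x,2r_k)\setminus B(x,\kappa r_k/2)$;
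\item[(ii)] every block of $x$ contains some $k$ such that $\mathcal P_k$ has a point in $B(x,\kappa r_k/2)$.
\end{itemize}

Suppose that $x\in E$ and that $z\in\mathcal P_k$ lies in $B(x,\kappa r_k/2)$. Any $x'\in E\cap B(x,r_k)$ is within distance $2r_k$ of $z$. By (i) for $x'$, it is then within distance $\kappa r_k/2$ of $z$. So $k$ is a gap of $E$ at $x$. Thus every block of $x$ contains a gap.

For a separated set $F\subset E$, all $k\ge N$ are gaps as well. By \eqref{eqblock} and Lemma \ref{lemplanes}, $F$ satisfies the assumptions of Lemma \ref{lemchart}. This proves the first assertion.

For fixed $x$, condition (i) and the conditions in (ii) for the different blocks are independent. Condition (i) has probability at least $\exp\bigl(-\sum_k\omega_k(B(x,2r_k))\bigr)$. Also,
$$\omega_k(B(x,\kappa r_k/2))\ge\ve_k(x)^2e^{-\Lambda_k(x)}.$$
So the condition for a given block has probability at least $\frac12\ve^2\exp(-\max_k\Lambda_k(x))$, with the maximum taken over the block. Altogether,
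$$\log\frac1{\PP(x\in E)}\lesssim\sum_{k<N}\Bigl(\omega_k(B(x,2r_k))+\ve_k(x)^2+\Lambda_k(x)\chi_{\{\Lambda_k(x)>\Lambda_*\}}\Bigr).$$
By Fubini, $\int\omega_k(B(x,2r_k))\,d\mu(x)=\int\phi_k\,d\mu$. We conclude by \eqref{eqeps} and Lemma \ref{lemballs}.
\end{proof}

\subsection{Proof of the estimate $\CZ_\delta\lesssim1+\AZ_\delta$}
Let $E_1,E_2,\dots$ be independent copies of the set $E$, and let $J(x)$ be the first $j$ such that $x\in E_j$. The mean of $J(x)$ is $1/\PP(x\in E)$. By Jensen's inequality and Lemma \ref{lemrandom}, we can fix a realization for which $\int\log J\,d\mu\lesssim1+\AZ_\delta$. Writing $J=J(X)$ and $p_j=\PP(J=j)$, we get
\begin{equation}\label{eqHJ}
H(J)\lesssim1+\AZ_\delta.
\end{equation}

Let $F_j$ be a maximal separated subset of $\{x:J(x)=j\}$, and let $\Phi_j:F_j\to\R^n$ be $\sqrt\lambda$-bilipschitz. Identify $\R^n$ with a subspace of $\R^d$, and define
$$f_j(\Phi_j(x)+v)=x+v\qquad\text{for }x\in F_j,\ v\in\R^n,\ |v|\le\kappa r_N.$$
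Since $F_j$ is separated, $f_j$ is well defined and is a chart, provided $\kappa$ is small.

Let $T$ be a point of $F_J$ nearest to $X$. Let $V$ be independent of $X$ and uniformly distributed in the ball of radius $\kappa r_N$ of $\R^n$. The law $\nu$ of $T+V$ satisfies $W_2(\mu,\nu)\le2r_N\le\delta$. It has the atlas $(p_j,f_j,\rho_j)$, where $\rho_j$ is the density of $\Phi_j(T)+V$ given $J=j$. The supports of the $\rho_j$ have bounded measure, and $r_N\approx\delta$. Therefore, by \eqref{eqT} applied to $(J,T)$,
\begin{align*}
\sum_jp_j\int\rho_j\log^+\!\rho_j&\le C+n\log\frac1\delta-H(T\,|\,J)\\
&\le C+\EZ(S)+H(J).
\end{align*}
Together with \eqref{eqHJ} and Lemma \ref{lement}, this proves the estimate for $\delta>0$.

Finally, let $\delta=0$ and $\AZ_0<\infty$. The construction gives measures $\nu_i\to\mu$, supported in a fixed ball, with atlases $(p_{i,j},f_{i,j},\rho_{i,j})$ of entropy at most $M\lesssim1+\AZ_0$. Arrange the weights in decreasing order. Then $p_{i,j}\le1/j$, and so $\sum_jp_{i,j}\log j\le M$. Along a subsequence, $p_{i,j}\to p_j$ with $\sum_jp_j=1$.

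Translate the domains of the charts into a fixed ball. Along a further subsequence, for each $j$ with $p_j>0$, the graphs of $f_{i,j}$ converge in the Hausdorff distance to the graph of a chart $f_j$. At the same time, $\rho_{i,j}$ converges weakly in $L^1$ to a density $\rho_j$, since these densities are bounded in $L\log L$. Then $(p_j,f_j,\rho_j)$ is an atlas of $\mu$. Its entropy is at most $M$, by lower semicontinuity and Fatou's lemma. This completes the proof of Theorem \ref{teomain}, apart from Lemma \ref{lemchart}.

\begin{proof}[Proof of Corollary \ref{coro}]
A measure with an atlas is rectifiable. Conversely, a rectifiable probability measure is a countable convex combination of measures having an atlas with one chart and a bounded density, by \cite[3.2.18]{Fe}. This gives (a).

For (b), an atlas of entropy $M'$ has some weight $p_j\ge e^{-M'}$. To see the sharpness, let $\mu$ be the normalized measure $\HH^n$ on $m$ disjoint parallel $n$-dimensional cubes of a fixed size. Then $\AZ_0\lesssim1+\log m$ by Theorem \ref{teomain}, while the image of any chart has $\mu$-measure $\lesssim1/m$.

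For (c), compose the charts with $\Psi$ or $\Psi^{-1}$, and apply Theorem \ref{teomain} with two values of $\lambda$.
\end{proof}

\section{Proof of Lemma \ref{lemchart}}\label{secchart}

The proof uses successive projections, as in the Reifenberg constructions of \cite{DT}, and restarts them at each gap. The constants in this section do not depend on $\kappa$. The assumptions pass to subsets of $F$, so we can argue by induction on $\#F$. We may suppose that $\#F\ge2$.

\subsection{Splitting into clusters}
Let $k_0\ge0$ satisfy $r_{k_0}/2<\diam F\le r_{k_0}$. Then $k_0$ is not a gap at any point. Let $\ell(x)$ be the first gap at $x$ after $k_0$, and put
$$F_x=F\cap B(x,r_{\ell(x)})\subset B(x,\kappa r_{\ell(x)}).$$
This is a proper subset of $F$.

Choose $x_1\in F$ with $\ell(x_1)$ minimal, then $x_2\in F\setminus F_{x_1}$ with $\ell(x_2)$ minimal, and so on until $F$ is exhausted. We obtain a set $G=\{x_i\}$ such that
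\begin{equation}\label{eqsep}
|x-x'|>\max(r_{\ell(x)},r_{\ell(x')})\quad\text{for distinct }x,x'\in G.
\end{equation}
The clusters $F_x$, $x\in G$, form a partition of $F$.

By induction there are $\sqrt\lambda$-bilipschitz maps $\Phi_x:F_x\to\R^n$ with $\Phi_x(x)=0$. We will construct a $(1+C\kappa)$-bilipschitz map $\Phi_G:G\to\R^n$. Granting this, define $\Phi=\Phi_G(x)+\Phi_x$ on $F_x$. Take $u\in F_x$ and $u'\in F_{x'}$ with $x\ne x'$. By \eqref{eqsep}, both $|u-u'|$ and $|\Phi(u)-\Phi(u')|$ equal $(1+O(\kappa))|x-x'|$. So $\Phi$ is $\sqrt\lambda$-bilipschitz if $\kappa$ is small, and the induction closes.

\subsection{The map $\Phi_G$}
For $k\ge k_0$, let $G_k=\{x\in G:\ell(x)>k\}$. Take a partition of unity $\{\psi_{k,j}\}_j$ of $\R^d$ with Lipschitz constants $\lesssim1/r_k$, whose supports have diameter at most $r_k$ and bounded overlap. If $\supp\psi_{k,j}$ meets $G_k$, choose a point $y$ of the intersection with $\ve_k(y)$ minimal. Denote $\pi_{k,j}=\pi_k^y$ and $P_{k,j}=P_k^y$.

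For $x\in G$, set $z_{\ell(x)}(x)=x$, and define recursively
$$z_k(x)=\sum_j\psi_{k,j}(x)\,\pi_{k,j}\bigl(z_{k+1}(x)\bigr),\qquad k_0\le k<\ell(x).$$
For the same values of $k$, put
$$e_k(x)=\sum_{k\le i<\ell(x)}2^{(k-i)/2}\ve_i(x)+2^{(k-\ell(x))/2}\kappa.$$
Then $e_{k+1}(x)\le\sqrt2\,e_k(x)$ and $\sum_ke_k(x)^2\lesssim\kappa^2$.

Use \eqref{eqnear} at the scale $\ell(x)-1$ and \eqref{eqcoh} at consecutive scales. This gives $\dist(x,L_k^x)\lesssim e_k(x)r_k$. By \eqref{eqcoh} and the minimal choice of $y$, also $|\pi_{k,j}(x)-x|\lesssim e_k(x)r_k$ whenever $\psi_{k,j}(x)\ne0$. The projections are $1$-Lipschitz, so
\begin{equation}\label{eqz}
|z_k(x)-x|\lesssim\sum_{k\le i<\ell(x)}e_i(x)r_i\lesssim e_k(x)r_k.
\end{equation}

Fix distinct points $x,x'\in G$, and let $D=|x-x'|$. Let $l\ge k_0$ be such that $r_{l+1}<D\le r_l$. By \eqref{eqsep}, $l<\min(\ell(x),\ell(x'))$. We write
$$e_k=e_k(x)+e_k(x'),\qquad P_k=P_k^x,\qquad v_k=z_k(x)-z_k(x').$$
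From \eqref{eqz} and \eqref{eqcoh} we get
$$|v_{l+1}|=(1+O(\kappa))D\quad\text{and}\quad|P_l^\perp v_{l+1}|\lesssim e_lD.$$

Now let $k_0\le k\le l$, and assume that
\begin{equation}\label{eqind}
|v_{k+1}|\le2D\quad\text{and}\quad|P_k^\perp v_{k+1}|\le c_3e_kD,
\end{equation}
with $c_3\ge1$ a constant to be fixed. With $z'=z_{k+1}(x')$, we have
$$v_k=\sum_j\psi_{k,j}(x)P_{k,j}v_{k+1}+\sum_j\bigl(\psi_{k,j}(x)-\psi_{k,j}(x')\bigr)\bigl(\pi_{k,j}(z')-z'\bigr).$$
Only boundedly many $j$ occur. For each of them, \eqref{eqcoh} and \eqref{eqz} give
$$|P_{k,j}-P_k|\lesssim e_k,\qquad|\pi_{k,j}(z')-z'|\lesssim e_kr_k.$$
The vector $\pi_{k,j}(z')-z'$ is annihilated by $P_{k,j}$. So the second sum has norm $\lesssim e_kD$, and its image under $P_k$ has norm $\lesssim e_k^2D$. For the first sum, notice that $|P_k^\perp P_{k,j}v_{k+1}|\lesssim e_kD$ and
$$|P_kP_{k,j}v_{k+1}-P_kv_{k+1}|\le|P_kP_{k,j}^\perp|\,|P_{k,j}^\perp v_{k+1}|\lesssim c_3e_k^2D.$$
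Therefore
\begin{equation}\label{eqstep}
|P_k^\perp v_k|\lesssim e_kD\quad\text{and}\quad\bigl||v_k|^2-|v_{k+1}|^2\bigr|\lesssim c_3^2e_k^2D^2,
\end{equation}
with implicit constants independent of $c_3$.

If $k>k_0$, the first estimate in \eqref{eqstep} and \eqref{eqcoh} give $|P_{k-1}^\perp v_k|\lesssim e_{k-1}D$, again with a constant independent of $c_3$. We fix $c_3$ larger than this constant and than the one for $k=l$. Since $\sum_ke_k^2\lesssim\kappa^2$, the second estimate in \eqref{eqstep} keeps $|v_k|\le2D$ if $\kappa$ is small. So \eqref{eqind} holds for all $k_0\le k\le l$, and we conclude that
$$|v_{k_0}|=(1+O(\kappa))D,\qquad|P_{k_0}^\perp v_{k_0}|\lesssim\kappa D.$$

By \eqref{eqcoh}, $|P_{k_0}^x-P_{k_0}^{x_1}|\lesssim\kappa$ for all $x\in G$. Hence the map
$$\Phi_G(x)=P_{k_0}^{x_1}z_{k_0}(x),$$
whose values lie in an $n$-dimensional subspace, is $(1+C\kappa)$-bilipschitz. \qed

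\end{document}
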